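\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pa}{\parallel}

\title{Chains of spikes guided along rays and limit sets without steady states in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large time behavior of bounded solutions of
$$\partial_t u-\Delta u=f(u),\qquad x\in\R^N .$$
Gallay and Slijep\v{c}evi\'c proved that for $N\le2$ the $\omega$-limit set of such a solution, for locally uniform convergence, always contains a steady state. We show that this fails for $N=3$, and hence for every $N\ge3$, with a smooth $f$ that depends on $u$ only. The same equation has non-stationary uniformly recurrent solutions and positive topological entropy.

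The solution consists of long chains of spikes of alternating signs, each guided along a ray. The chains stretch towards the origin and die, leaving shorter chains that do the same.
\end{abstract}

\section{Introduction}

Let $u$ be a bounded solution, for $t>0$, of the reaction-diffusion equation
\begin{equation}\label{main}
\partial_t u-\Delta u=f(u),\qquad x\in\R^N .
\end{equation}
Its limit set $\omega(u)$ consists of the locally uniform limits of $u(t_n,\cdot)$ as $t_n\to+\infty$. Our question is whether $\omega(u)$ must contain a steady state.

In a bounded domain the energy decreases, and every limit is a steady state. In $\R^N$, convergence is known for several classes of non-negative localized solutions \cite{BJP,DP}. In general, however, energy can come in from infinity, and $\omega(u)$ may contain non-stationary elements \cite{ER,PY}. Gallay and Slijep\v{c}evi\'c \cite{GS1,GS2} proved that if $N\le2$ it still contains at least one steady state. For $N\ge3$ their method only bounds the mean dissipation in a ball of radius $R$ by $CR^{N-2}$, and they gave time-periodic examples with a non-linearity that depends on $x$. For equation \eqref{main} itself the case $N\ge3$ was left open; see Section 2.2 of the survey \cite{P}. The recent non-convergent solutions of Rossi and Tough \cite{RT} do not decide it, since they solve heterogeneous equations and their limit sets contain steady states. We know of no published answer in any dimension $N\ge3$.

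A solution in $\R^3$ is also a solution in all higher dimensions. The following result therefore settles the question for every $N$.

\begin{theorem}\label{thm}
There exist $f\in C_c^\infty(\R)$, constants $R,T,c>0$ and a bounded solution $u$ of \eqref{main} on $\R\times\R^3$ such that
\begin{equation}\label{osc}
\max_{|x|\le R}\ \max_{t,t'\in[t_0,t_0+T]}|u(t,x)-u(t',x)|\ge c\qquad\text{for all } t_0\in\R .
\end{equation}
In particular, $\omega(u)$ contains no steady state.
\end{theorem}

\begin{corollary}\label{cor}
For this $f$ and for $M$ large, consider the flow of time translations on the compact set of entire solutions in $\R^3$ with $|u|\le M$. It has a minimal set, and an invariant probability measure, whose support contains no steady state. Its topological entropy is positive.
\end{corollary}

The function $f$ is designed for the purpose and $u$ changes sign. We make no claim for a prescribed non-linearity such as $u-u^3$.

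Our setting bears some resemblance to that of Berestycki and Chapuisat \cite{BC}, where absorption away from a line can replace the wall of a cylinder. A solution in the whole space then decays exponentially across the line, and propagation is guided along it. We take $f(u)=-u$ near $0$ and use this absorption to run infinitely many guides at once, along rays issuing from the origin. In \cite{BC} the environment prescribes the guide. Equation \eqref{main} is homogeneous, so the solution has to build its own guides, and most of our work goes into this.

A guide is a chain of positive spikes with small negative spikes between them. It has an unstable equilibrium, from which it can stretch by a fixed fraction of its length. Its inner end then advances towards the origin. At that point most of the chain dies, except for one or two short pieces, which repeat the process on a smaller scale. Because of this branching, only about $r^{2-a}$ chains, for some $a>0$, are needed at distance $r$ to feed the origin at a constant rate. So there is room in $\R^3$ to keep them far apart. We construct the motion backward in time, where a chain behaves like a stable elastic rod.

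The reduction of interacting fronts or pulses to differential equations is due to Carr and Pego \cite{CP}, Ei \cite{Ei} and Mielke and Zelik \cite{MZ}, among others. We prove the version we need by the method of exponential weights \cite{VvG}. Steady states made of balanced spikes of both signs appear in \cite{AMPW}.

\begin{notation}
The main parameter is a large length $h$. We put $\ep=e^{-h}$, $\nu=h^{-3}$ and $K(r)=e^{-r}/r$. Unless stated otherwise, $C,c>0$ do not depend on $h$ or on the number of spikes, and $o(1)$ refers to $h\to\infty$. We write $A\lesssim B$ for $A\le h^CB$. Statements on derivatives concern orders at most $20$.
\end{notation}

Section \ref{s2} describes one spike, and Section \ref{s3} reduces \eqref{main} to a differential equation for many spikes. Sections \ref{s4} and \ref{s5} treat a single chain, first at rest and then in motion. The chains are assembled in Section \ref{s6}.

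\section{Preliminary results}\label{s2}

\subsection{The non-linearity}

The equation $\Delta Q-Q+Q^3=0$ has a positive radial decaying solution in $\R^3$, and the kernel of its linearization is spanned by the $\partial_jQ$ \cite{Kw,We}. Let $g(u)=u^3\chi_0(u/\theta)$, where $\chi_0$ is smooth and non-decreasing, vanishes exactly on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. Then $g-u_+^3\to0$ in $C^1$ as $\theta\to0$. For small $\theta$, the implicit function theorem in radial functions gives a positive solution $W$ of $\Delta W-W+g(W)=0$ close to $Q$. The operator $\mathcal L=\Delta-1+g'(W)$ has only three eigenvalues near $0$, so its kernel is spanned by the $\partial_jW$.

We fix such a $\theta<W(0)/4$ and set
\begin{equation}\label{f}
f(u)=-u+g(u)-\kappa g(-u/\kappa),\qquad \kappa=\frac{K'(2h)}{K'(h)}=\Big(\frac12+o(1)\Big)\ep .
\end{equation}
Both $W$ and $-\kappa W$ are steady states, and $f(u)=-u$ on $[-\kappa\theta,\theta]$. At the end we cut $f$ off outside the range of our solutions.

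\begin{lemma}
The equation $\partial_tP=\Delta P-P+g(P)$ has a radial entire solution $0<P<W$ that tends to $W$ exponentially in $C^1$ as $t\to-\infty$, and to $0$ uniformly as $t\to+\infty$.
\end{lemma}
\begin{proof}
Let $0<V\le W$ be a steady state. Cross-multiplying the equations, as in the uniqueness proof for profiles in \cite{BC}, gives $\int VW\,(g(W)/W-g(V)/V)=0$. Hence $V=W$ on $\{W>\theta\}$, and then everywhere by the strong maximum principle.

For $0<a<1/2$ the solution issued from the super-solution $(1-a)W$ therefore decreases to $0$. Shift time so that it equals $W(0)/2$ at $(0,0)$, and let $a\to0$. The limit decreases from $W$ to $0$. Its convergence to $W$ is exponential because $W$ is hyperbolic among radial functions.
\end{proof}

\subsection{One spike in a weak field}

Put $m_0=\int(\partial_1W)^2$. In the next lemma $\varphi$ is the field created by the other spikes, and $\lambda$ is the resulting velocity.

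\begin{lemma}\label{spike}
There are $\rho,t_*,\mu_0>0$ and a time translate of $P$, with $P(0,0)\ge0.9\,W(0)$, for which the following holds. Let $\DD=(-\infty,t_*]\times B_\rho$ and $|\varphi|_t=\sup_se^{-\mu_0|t-s|}\|\varphi(s)\|_\infty$. To every Borel function $\varphi$ on $\DD$ with small supremum norm one can assign bounded functions $w\ge0$ and $\lambda(t)\in\R^3$ such that
\begin{equation}\label{w}
\partial_tw=\Delta w-w+\lambda\cdot\nabla w+q,\qquad q=\mathbf 1_{\DD}\,g(w+\varphi),\qquad\text{in }\R\times\R^3,
\end{equation}
with these properties.
\begin{enumerate}
\item[i)] $\lambda=0$ for $t>0$, $|w-P|+|\lambda|\le C\|\varphi\|_\infty$, and $w\le\theta/4$ outside $\DD$.
\item[ii)] The map $\varphi\mapsto(w,q,\lambda)$ commutes with $O(3)$. Its $j$-th derivative in the directions $\varphi_1,\dots,\varphi_j$ is bounded at time $t$ by $C\prod_i|\varphi_i|_t$.
\item[iii)] For $t\le0$,
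$$D\lambda[\varphi]\varphi_1(t)=-\frac1{m_0}\int\varphi_1(t)\nabla g(W)+O\big(\|\varphi\|_\infty+e^{\mu_0t}\big)|\varphi_1|_t .$$
\end{enumerate}
There is also an \emph{immortal} version, with $\DD=\R\times B_\rho$, with $W$ in place of $P$, and without the condition $\lambda=0$. It commutes with time translations, satisfies iii) for all $t$ without the term $e^{\mu_0t}$, and differs from the first version by at most $Ce^{\mu_0t}$ for $t\le0$.
\end{lemma}

\begin{proof}
The operator $\mathcal L$ has finitely many non-negative eigenvalues, with exponentially decaying eigenfunctions. Let $\pi_s$ be the projection that removes them. Then
$$\|e^{t\mathcal L}\pi_sH\|_{C^1}\le C(1+t^{-1/2})e^{-ct}\|H\|_\infty .$$
Indeed, subtracting $e^{t(\Delta-1)}\pi_sH$ leaves a solution whose source is compactly supported and decays exponentially in time. The spectral theorem in $L^2$ and local parabolic estimates apply to its stable part.

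For $t\le0$ we solve $\partial_t\psi-\mathcal L\psi=H+\lambda\cdot\nabla W$ as follows. We take $\lambda=-m_0^{-1}\int H\nabla W$, integrate the stable part from $-\infty$, and integrate the unstable part backward from the value $0$ at $t=0$. The map $H\mapsto(\psi,\nabla\psi,\lambda)$ is bounded for supremum norms, also with time weights of small exponential rate.

Choose $\rho$ with $W\le\theta/8$ outside $B_\rho$. Then $w=P+\psi$ solves \eqref{w} for $t\le0$ if
$$H=\mathbf 1_{B_\rho}\big[g(P+\psi+\varphi)-g(P)-g'(W)\psi\big]+\lambda\cdot\nabla(P-W+\psi).$$
Translate $P$ so that $P-W$ is small in $C^1$ for $t\le0$. This equation is then a contraction in all the norms above. Continue $w$ to $t>0$ by the Cauchy problem with $\lambda=0$, and take $t_*$ with $P(t_*)\le\theta/8$. This gives i), and differentiating the fixed point equation gives ii) and iii).

The immortal version is obtained in the same way on $\R$. For $t\le0$, the two functions $w-W$ solve the same contraction equation up to a bounded combination of unstable modes. The weight $e^{\mu_0t}$ gives the last claim.
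\end{proof}

With $\Gamma$ the heat kernel, Duhamel's formula reads
\begin{equation}\label{duh}
w(t,y)=\int_0^\infty\!\!\int e^{-s}\,\Gamma\Big(s,\,y-y'+\int_{t-s}^t\lambda\Big)\,q(t-s,y')\,dy'\,ds .
\end{equation}
If $|\lambda|\le C/h$, the inequality $\Gamma(s,y+sv)\le\Gamma(s,y)e^{|y||v|/2}$ gives
\begin{equation}\label{decay}
w\le C|y|^{-1}e^{-(1-C/h)|y|}\quad(|y|\ge2\rho),\qquad w\le Ce^{-(|y|+t_+)/3},
\end{equation}
where $t_+$ is omitted in the immortal case. When $|y|+t_+$ is large, the same bounds hold for the derivatives of \eqref{duh} in $y$ and $q$. They hold for the derivatives in $\lambda$ up to powers of $|y|+t_+$. Here the variations may grow like $e^{Cs/h}$ in the past.

Let $A_0=\int g(W)\sinh|y|/|y|$. The mean value property for $\Delta-1$ gives $W=A_0K(|y|)/4\pi$ outside $B_\rho$ and, for $|X|>2\rho$,
\begin{equation}\label{gamma}
-\frac1{m_0}\int W(X+y)\,\nabla g(W)(y)\,dy=\gamma\nabla K(|X|),\qquad\gamma=\frac{A_0^2}{4\pi m_0}.
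\end{equation}

\section{Arrays of spikes. Reduction to a differential equation.}\label{s3}

A \emph{chain} with $n$ bonds is a set of \emph{particles} $p\in\{0,\frac12,1,\dots,n\}$. The integers are \emph{atoms}, with amplitude $c_p=1$. The others are \emph{bonds}, with $c_p=-\kappa$.

\begin{definition}
An \emph{array} is a finite disjoint union of chains with the following data.
\begin{itemize}
\item Extinction times $t_p\in\R\cup\{+\infty\}$, that of a bond being at most those of its two atoms. The particle $p$ is \emph{active} when $t\le t_p+t_*$.
\item For each $t$, a partition of the chains into intervals, called \emph{groups}. An active bond lies in the same group as its atoms.
\item \emph{Clearances} $d_{pp'}(t)\ge0$, Borel in $t$, equal to $2(h-1)|p-p'|$ within a group.
\end{itemize}
With $\varpi_{pp'}=\exp\big(-\frac14(d_{pp'}(t)+(t-t_{p'})_+)\big)$, we require for active $p$ that
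\begin{equation}\label{foreign}
\sum_{p'\text{ outside the group of }p}\varpi_{pp'}\le\ep^{10}.
\end{equation}
An \emph{isolated chain} is an array that is a single group at all times. It is \emph{immortal} if all $t_p=+\infty$.
\end{definition}

Given fields $\varphi_p$, let $(w_p,q_p,\lambda_p)$ be given by Lemma \ref{spike}, translated in time by $t_p$, or in the immortal version if $t_p=+\infty$. We look for a solution of \eqref{main} of the form
\begin{equation}\label{u}
u(t,y)=\sum_pc_p\,w_p\big(t,y-X_p(t)\big).
\end{equation}
The system for $\varphi_p$ and $X_p$ contains cut-offs, so that it makes sense for all positions. Let $\Theta$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Put $\Theta_{pp'}=\Theta(|X_p-X_{p'}|-d_{pp'})$ if $d_{pp'}>0$, and $\Theta_{pp'}=1$ otherwise. We impose
\begin{equation}\label{phi}
\varphi_p(t,y)=\sum_{p'\ne p}\frac{c_{p'}}{c_p}\,\Theta_{pp'}\,w_{p'}(t,y+X_p-X_{p'}).
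\end{equation}
For atoms we write $x_i=X_i$ and require $\dot x_i=\lambda_i$.

Next consider a bond $p$ whose atoms are at $x_\pm$. Put $r=x_+-x_-$. Let $e=r/|r|$ for $|r|\ge h$, extended smoothly and equivariantly, and put $v^\perp=v-(v\cdot e)e$. The unknowns are $\zeta^1\in\R$ and $\zeta^2\in\R^3$, and for $t\le t_p$
$$X_p=\tfrac12(x_++x_-)+Z,\qquad Z=\zeta^1e+(\zeta^2)^\perp .$$
After $t_p$ the position $X_p$ is constant. Let $\chi$ be a cut-off in $\big||r|-2h\big|$, equal to $1$ below $a_0$ and to $0$ above $2a_0$, where $a_0\le\frac1{10}$ is a small constant. Put
$$Y=\lambda_p-\tfrac12(\lambda_++\lambda_-)-\partial_rZ\,(\lambda_+-\lambda_-),\qquad\nu_1=\frac{4\gamma}h,\qquad\nu_2=\frac{4\gamma}{h^2}.$$
We require $\zeta$ to be bounded, with $\zeta^2(t_p)=0$ if $t_p<\infty$, and
\begin{equation}\label{zeta}
\dot\zeta^1+\nu_1\zeta^1=\chi\,(Y\cdot e+\nu_1\zeta^1),\qquad
\dot\zeta^2-\nu_2\zeta^2=\chi\,(Y-\nu_2\zeta^2)^\perp .
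\end{equation}
When $\chi=1$, these equations give $\dot X_p=\lambda_p$.

\begin{proposition}\label{red}
For $h$ large, every array has a vector field $F(t,x)$ on the positions of its atoms such that each solution of $\dot x=F(t,x)$ extends to a solution of the system above. The field commutes with isometries and with reversal of chains. It and its derivatives in $x$ are $\lesssim\ep^2$ in $\ell^\infty$. Moreover:
\begin{enumerate}
\item[i)] In an isolated chain, $|\partial F_i/\partial x_j|\lesssim\ep^{2+1.8(|i-j|-1)}$ for $j\ne i$. Removing end portions whose atoms are at index distance at least $M\ge1$ from $i$ changes $F_i$ by $\lesssim\ep^{2+1.8(M-1)}$.
\item[ii)] Suppose that for $|t-t_0|\le M$ a subchain $\CC$ lies in one group, and that $\sum_{p'\notin\CC}\varpi_{pp'}\le\varsigma$ for active $p\in\CC$. Let $F^\CC$ be the field of $\CC$ as an isolated chain, where all extinction times beyond some $t_1\ge t_0+M$ may be replaced by $+\infty$. Then at time $t_0$,
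$$|F_i-F_i^\CC|\lesssim\ep^{-1}\varsigma+\ep^2e^{-\nu M/2},\qquad i\in\CC .$$
\item[iii)] Let $I$ be an interval with all $t_p\ge\min I$. Suppose that on $I$ we have $\chi=1$ for bonds with $t\le t_p$, and $\Theta_{pp'}=1$ for active $p$. Then \eqref{u} solves \eqref{main} on $I\times\R^3$, and $|u|\le C$. Outside the balls $X_p+B_\rho$ of the active particles, $u\le\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an invariant set.} Fix $t_0$ and $x^0$. Consider the triples $(x,\zeta,\varphi)$ for which $x(t_0)=x^0$, each $x_i$ is $\ep$-Lipschitz, and
$$|\varphi_i|\le\ep^{3/2}\ \text{(atoms)},\qquad|\varphi_p|\le C_0/h,\quad|\zeta^1|\le h^{-1/2},\quad|\zeta^2|\le C_1\ \text{(bonds)}.$$
We compute a new $\varphi$ from \eqref{phi}, and from it the velocities $\lambda$. Integration gives a new $x$. The new $\zeta$ solves \eqref{zeta} with the old $x$ and $\zeta$ on the right.

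By \eqref{decay}, a term of \eqref{phi} from the same group is
\begin{equation}\label{coupling}
\lesssim|c_{p'}/c_p|\,(C\ep)^{2|p-p'|}.
\end{equation}
The other groups contribute $\lesssim\ep^9$. So the sum of all terms is $\lesssim\ep^2$, except for the action on a bond of its own two atoms. That action is at most $C/h$, which fixes $C_0$. Its derivative in $\zeta^1$ is $O(h^{-1})$. Its derivative in $\zeta^2$ is $O(h^{-2})$, since the displacement is transverse to the direction of the source up to an angle $O(1/h)$.

Where $\chi\ne0$, Lemma \ref{spike} iii), \eqref{duh} and \eqref{gamma} give
$$Y=\Phi+O\big(h^{-2}+h^{-1}e^{\mu_0(t-t_p)}\big),\qquad\Phi=-\frac\gamma\kappa\nabla_Z\big[K(|Z+\tfrac r2|)+K(|Z-\tfrac r2|)\big],$$
with a constant independent of $C_1$. The function $\Phi$ vanishes at $Z=0$. In the splitting $\R e\oplus e^\perp$, its Jacobian has diagonal blocks $-\nu_1$ and $\nu_2I$ up to a relative error $O(a_0)+o(1)$, and off-diagonal blocks $O(h^{-2})$.

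Solving \eqref{zeta} multiplies a bounded source by at most $1/\nu_1$ or $1/\nu_2$, and the source $e^{\mu_0(t-t_p)}$ by at most $C$. For $a_0$ small, the new functions thus satisfy $|\zeta^1|\le\frac13h^{-1/2}+O(1/h)$ and $|\zeta^2|\le\frac13C_1+C$. The set is invariant if $C_1$ is large.

\emph{Step 2: contraction.} Measure differences in supremum norm with the weight $e^{-\nu|t-t_0|}$; note that $\nu\ll\nu_2$. Let $D_0$ be the largest difference of $(x_i,\varphi_i)$ over the atoms. Let $D_1,D_2,D_3$ be the largest differences of $\zeta^1,\zeta^2,\varphi_p$ over the bonds, and put $D=\sum D_j$. The estimates of Step 1 and Lemma \ref{spike} ii), iii) give for the images
\begin{align*}
D_0'&\le h^C\ep^2D,\\
D_1'&\le\tfrac13D_1+Ch^{-1}D_2+h^C(D_0+\ep^2D),\\
D_2'&\le\tfrac13D_2+CD_1+h^C(D_0+\ep^2D),\\
D_3'&\le Ch^{-1}D_1+Ch^{-2}D_2+h^C(D_0+\ep^2D).
\end{align*}
This is a contraction for the norm $h^{C'}D_0+h^{1/2}D_1+D_2+D_3$ with $C'$ large. Define $F_i(t_0,x^0)=\lambda_i(t_0)$ at the fixed point. By uniqueness, the fixed point satisfies $\dot x=F(t,x)$.

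\emph{Step 3: derivatives and locality.} Differentiate the iterates $j$ times in $x^0$, and use the weight $e^{-j\nu|t-t_0|}$. The highest derivatives obey the inequalities of Step 2, with products of lower derivatives as sources. By induction on $j$, these sources are $\lesssim\ep^2$ for atoms and $\lesssim1$ for bonds. The bounds pass to the limit.

For i), let $M_j$ be the index distance from the atom $j$ to the set of atoms that are moved or removed. For a bond, let $M_p$ be the smaller of the values at its atoms. Multiply the differences at $p$ by $\ep^{-1.8M_p}$. The action of an atom on its own bonds is not increased. By \eqref{coupling}, the other couplings now sum to $\lesssim\ep^{0.2}$. So Step 2 still applies, and the differences at $p$ are $\lesssim\ep^{1.8M_p}$ times those at the modified sites. One more use of \eqref{coupling} proves i).

For ii), insert the fixed point of the array into the system of $\CC$. For $|t-t_0|\le M$ the defect due to other particles is $\lesssim\varsigma/\kappa$. At other times it is $\lesssim\ep^2$ for atoms and $\lesssim1$ for bonds. Replacing $t_p$ by $+\infty$ changes $(w_p,q_p,\lambda_p)$ by $O(e^{\mu_0(t-t_p)})$ and $\zeta^2$ by $O(e^{\nu_2(t-t_p)})$ before $t_p$, and positions at most linearly afterwards. By Step 2, all weighted differences are $\lesssim\ep^{-1}\varsigma+e^{-\nu M/2}$. The second term gains a factor $\ep^2$ in $\lambda_i$, by \eqref{coupling} and because $\lambda_i=0$ when $\varphi_i=0$.

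\emph{Step 4: proof of iii).} On $I$ we have $\dot X_p=\lambda_p$ for all $p$, so
$$\partial_tu-\Delta u+u=\sum c_pq_p(t,y-X_p).$$
Consider the particles with $|y-X_p|+(t-t_p)_+\le\mathsf R$. At time $\max(t-\mathsf R,\min I)$ they are active, lie within $2\mathsf R$ of $y$, and are at least $h-1$ apart. So there is at most one if $\mathsf R<h/5$, and at most $C\mathsf R^3$ otherwise. By \eqref{decay}, all the terms $w_p(t,y-X_p)$ but one have sum $o(1)$.

Outside the active balls this gives $-\kappa\theta\le u\le\theta$, so $f(u)+u=0$. In the ball of an active particle we have $u=c_p(w_p+\varphi_p)$, and the term of \eqref{f} of the opposite sign vanishes. There $f(u)+u=c_pq_p$.
\end{proof}

\section{The case of a single chain. Stationary profiles.}\label{s4}

In this section the chain is isolated and immortal, with $n$ bonds. We write $d(i)=\min(i,n-i)$. The field $F$ is autonomous, and all quantities at time $t$ are functions of $x(t)$. In particular \eqref{u} takes the form $u(t)=U(x(t))$.

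Let $\mathcal O$ be the set where the vectors $x_j-x_{j-1}$ have length within $a_0$ of $2h$, and direction within $1/h$ of a common one. On $\mathcal O$ all cut-offs equal $1$.

\subsection{Gradient structure}

We reverse and rescale time:
$$\tau=-\ep^2t,\qquad V=-\ep^{-2}F,\qquad\EE=-\ep^{-2}\int\Big(\tfrac12|\nabla U|^2-\int_0^Uf\Big).$$
Let $G_{ij}=\int\partial_{x_i}U\otimes\partial_{x_j}U$. Multiplying \eqref{main} by $\partial_{x_i}U$ gives
\begin{equation}\label{grad}
G\,V=-\nabla\EE\qquad\text{on }\mathcal O .
\end{equation}
The fields $\varphi_p$ are smooth in $y$, and hence so are the $w_p$ and their variations. Step 3 above and \eqref{decay} give
$$|\partial_{x_i}U+\nabla W(y-x_i)|\lesssim\ep\sum_p\ep^{1.8(|p-i|-1)_+}e^{-|y-X_p|/2}.$$
Consequently
\begin{equation}\label{G}
|G_{ij}-m_0\delta_{ij}I|\lesssim\ep\,e^{-|i-j|}.
\end{equation}

The quantities $V_i$, $G_{ij}$ and $\partial_{x_i}\EE$ are \emph{local} in the following sense. They and their derivatives up to order $10$ are $\lesssim e^{-c\,\mathrm{diam}}$, where diam is the diameter of the set of indices involved. Removing atoms at index distance $M$ changes them by $\lesssim e^{-cM}$. This follows by interpolation between the decay estimates of Step 3 and the bounds on higher derivatives. By translation invariance, the same holds for derivatives with respect to the vectors $x_j-x_{j-1}$.

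\subsection{Existence and stiffness of the equilibrium}

A configuration is \emph{straight} if $x_i=\xi_ie$ for a unit vector $e$. We then put $\ell_j=\xi_j-\xi_{j-1}$ and define the tension
$$T_j=\partial\EE/\partial\ell_j=\sum_{i<j}(GV)_i\cdot e .$$
By symmetry $G_{ij}$ acts as a scalar $G^\pa_{ij}$ along $e$, and as a scalar $G^\perp_{ij}$ across $e$. For a displacement $\psi=(\psi^\pa,\psi^\perp)$ we write
$$\nabla\psi_j=\psi_j-\psi_{j-1},\qquad\psi'_j=\nabla\psi_j/\ell_j,\qquad\psi''_j=\psi'_{j+1}-\psi'_j .$$
The Hessian at a straight configuration has the form
\begin{equation}\label{hess}
D^2\EE(\psi,\psi)=\sum_{j,l}\frac{\partial T_j}{\partial\ell_l}\nabla\psi^\pa_j\nabla\psi^\pa_l+\sum_j\frac{T_j}{\ell_j}|\nabla\psi_j^\perp|^2+\sum_{j,l}b_{jl}\,(\psi^\perp)''_j\cdot(\psi^\perp)''_l .
\end{equation}
Indeed, by rotation invariance the transverse Hessian $H$, minus the second sum, annihilates affine functions of $\xi$. Testing it on $(\xi_j-\xi)_+$ and $(\xi-\xi_l)_+$ gives
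\begin{equation}\label{b}
b_{jl}=\sum_{i<j,\ i'>l}(\xi_j-\xi_i)(\xi_{i'}-\xi_l)H_{ii'},\qquad j\le l .
\end{equation}

\begin{proposition}\label{chain}
There is $\ell_*=2h+o(1)$ such that the following holds for $n$ large.
\begin{enumerate}
\item[i)] There is a straight equilibrium $\xi^*$, symmetric about its center, with
$|\xi_i^*-i\ell_*|\lesssim\ep^{1.8}e^{-cd(i)}$.
\item[ii)] At straight configurations with $|\ell_j-\ell_j^*|\le\ep^9$ we have, in operator norm,
$$\Big(\frac{\partial T_j}{\partial\ell_l}\Big)=\frac{m_0\gamma}{4h}\,(I+o(1)),\qquad(b_{jl})=\frac{13}{144}\,m_0\gamma\,\ep^2\,(I+o(1)).$$
\item[iii)] For $\ell_j\equiv\ell_*+s$, let $\sigma(s)$, $\mu(s)$, $\mu^\perp(s)$ be the limits of $T_j$, $\sum_lG^\pa_{jl}$, $\sum_lG^\perp_{jl}$ as $d(j)\to\infty$. Then $\sigma(0)=0$ and $\mu(0)=\mu^\perp(0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: uniform chains.} Let $\ell_j\equiv\ell$. The bonds lie within $o(1)$ of the midpoints, all velocities are $\lesssim\ep^2$, and $q_p=g(W)+O(1/h)$. By \eqref{gamma},
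\begin{align*}
V_0\cdot e&=\gamma\ep^{-2}\big(K'(\ell)-\kappa K'(\ell/2)\big)+o(1/h)\\
&=\frac\gamma{2h}\big(e^{h-\ell/2}-e^{2h-\ell}+o(1)\big).
\end{align*}
In a chain symmetric about the atom $i$ we have $V_i=0$. Proposition \ref{red} i) thus gives $|V_i|\lesssim\ep^{1.8d(i)}$. By \eqref{G}, the limiting tension is $(m_0+o(1))V_0\cdot e+O(h^C\ep^{1.8})$. It vanishes at some $\ell_*=2h+o(1)$. For this length,
\begin{equation}\label{T}
|V_i|\lesssim\ep^{1.8},\qquad|T_j|\lesssim\ep^{1.8}e^{-cd(j)}.
\end{equation}

\emph{Step 2: rules for linearizing.} At a straight configuration with $\ell_j=2h+o(1)$, displace the atom $l$ by a unit vector and denote the variations by $\delta$. The time derivative of any variation is $\lesssim\|\delta\dot x\|_\infty$. For a bond this applies in particular to $\delta\lambda_p=\delta\dot X_p$. Up to errors of this size, the linearized problem is therefore static, with $\delta\lambda_p=0$ for bonds.

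Let $p'$ be at distance $d$ from $p$, and put $a(d)=-K'(d)/d\sim e^{-d}/d^2$. Lemma \ref{spike} iii), \eqref{duh} and \eqref{gamma} give two rules.
\begin{itemize}
\item The displacement $\delta X_{p'}-\delta X_p$ enters $\delta\lambda_p$ with the factor $\gamma\frac{c_{p'}}{c_p}(1+o(1))$ times $-K''(d)$ if it is axial, or times $a(d)$ if it is transverse. It contributes at most the same order to $\delta q_p$.
\item The variation $\delta q_{p'}$ contributes $O\big(|c_{p'}/c_p|K(d)\,\|\delta q_{p'}\|_\infty\big)$ to $\delta\lambda_p$ and $\delta q_p$.
\end{itemize}

\emph{Step 3: axial displacements.} Here $\|\delta\dot x\|_\infty\lesssim\ep^2$. The bond $l-\frac12$ has $\delta X=\frac12+o(1)$ and $\delta q=O(1/h)$. Hence
$$\delta V_{l-1}=\gamma\ep^{-2}\big(K''(2h)-\tfrac12\kappa K''(h)\big)+o(1/h)=\frac\gamma{4h}(1+o(1)).$$
For $j\le l$ we have $\partial T_j/\partial\ell_l=-\sum_{i<j,\,i'\ge l}\partial_{\xi_i}\partial_{\xi_{i'}}\EE$. Use \eqref{grad}, \eqref{G}, \eqref{T} and Proposition \ref{red} i). At $\ell_j\equiv\ell_*$, the diagonal entries of this matrix are $\frac{m_0\gamma}{4h}(1+o(1))$, and the others are $\lesssim\ep e^{-c|j-l|}$.

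We now solve $T=0$ by the inverse function theorem in the norm $\sup_je^{cd(j)}|\ell_j-\ell_*|$, with $c$ small. In view of \eqref{T}, this gives i) and the first half of ii).

\emph{Step 4: transverse displacements at $\xi^*$.} Here $H=-G^\perp DV$. Formula \eqref{b} involves only entries with $|i-i'|\ge2$, and $T=0$. So \eqref{hess}, \eqref{G} and Proposition \ref{red} i) give $\|DV\|\lesssim\ep^{1.8}+\ep\|DV\|$ in $\ell^\infty$. It follows that $\|\delta\dot x\|_\infty\lesssim\ep^{3.8}$, which is negligible below. We apply the two rules to successive particles.

The bond $l-\frac12$ has $\delta X=\frac12+o(1)$ and $\delta q=O(h^{-2})$. The atoms $l$ and $l-1$ then have $\delta q=O(\ep^2h^{-2})$.

For the bond $l-\frac32$, the contributions of the second rule are $O(\ep^2h^{-3})$. Its equation $\delta\lambda=0$ gives
$$2a(h)\,\delta X_{l-3/2}=a(3h)-\tfrac12\kappa a(2h)+o(\ep^3h^{-2}),\qquad\delta q_{l-3/2}=O(\ep^2h^{-2}).$$

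For the atom $l-2$, the contributions of the second rule are $O(\ep^4h^{-3})$. Therefore
\begin{align*}
\delta F_{l-2}&=\gamma\big[a(4h)-\tfrac12\kappa a(3h)-\kappa a(h)\,\delta X_{l-3/2}\big]+o(\ep^4h^{-2})\\
&=\gamma\big[a(4h)-\kappa a(3h)+\tfrac14\kappa^2a(2h)\big]+o(\ep^4h^{-2})\\
&=\gamma\frac{\ep^4}{h^2}\Big[\frac1{16}-\frac1{18}+\frac1{64}+o(1)\Big]=\gamma\frac{\ep^4}{h^2}\Big[\frac{13}{576}+o(1)\Big].
\end{align*}
All other particles contribute a higher power of $\ep$, by \eqref{coupling} and Step 3 of the proof of Proposition \ref{red}.

Thus $H_{l-2,l}=m_0\gamma\ep^2h^{-2}(\frac{13}{576}+o(1))$, while $|H_{ii'}|\lesssim\ep^{2.8}e^{-c|i-i'|}$ for $|i-i'|\ge3$. Formula \eqref{b} gives the second half of ii) at $\xi^*$. Locality extends it to $|\ell_j-\ell_j^*|\le\ep^9$.

\emph{Step 5: isotropy.} The function $U=U(\xi^*e)$ is an exponentially decaying steady state. Multiply its equation by $y_j\partial_jU$ and integrate. This shows that $\int(\partial_jU)^2$ equals the energy of $U$ in every direction. Since $\sum_i\partial_{x_i}U=-\nabla U$, we get $\sum_{i,j}G^\pa_{ij}=\sum_{i,j}G^\perp_{ij}$. Divide by $n$ and let $n\to\infty$.
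\end{proof}

\section{The case of a single chain. Motion along a ray.}\label{s5}

We now show that, in the time $\tau$, a stretched chain contracts and so drags its inner end outward. Let
$$\eta=\ep^{3/2},\qquad\ep^{10}\le\delta\le2\ep^{10}.$$
We first take $h$ large, then a number $L$ large, and then $n$ large. The constants in $\lesssim$ do not depend on $L$ or $n$. Dots denote derivatives in $\tau$, and $\|\cdot\|$ is the $\ell^2$ norm.

\subsection{An approximate solution}

Let $\vartheta$ be smooth on $[0,1]$ and symmetric about $\frac12$, with $0\le\vartheta\le\sin\pi y$ and $|\vartheta'|\le C$. We take $\vartheta=0$ on $[0,3/L]$ and $\vartheta=\sin\pi y$ on $[4/L,\frac12]$. Let $\Xi(t,y)$ solve
\begin{equation}\label{cont}
\mu(s)\,\partial_t\Xi=\partial_y\sigma(s),\quad s=\partial_y\Xi,\qquad s|_{y=0,1}=0,\qquad\Xi(0,y)=\delta\int_0^y\vartheta .
\end{equation}
The function $\mathsf a=\int_0^s\sigma'/\mu$ solves $\partial_t\mathsf a=(\sigma'/\mu)\,\partial_y^2\mathsf a$, where $\sigma'/\mu=\frac\gamma{4h}(1+o(1))$. Compare $\mathsf a$ with multiples of $\sin\pi y$, and apply the maximum principle and Schauder estimates to $\partial_y\mathsf a$. With $c_1=c/h$, this gives a global solution satisfying
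\begin{equation}\label{sup}
\begin{gathered}
0\le s\lesssim\delta e^{-c_1t}\sin\pi y,\qquad|\partial_ys|\lesssim\delta e^{-c_1t},\\
|\partial_ts|+|\partial_y^2s|\lesssim\delta(1+t^{-1/2})e^{-c_1t}.
\end{gathered}
\end{equation}
Higher derivatives are $O(\delta e^{-c_1t})$, with constants depending on $h$ and $L$. Moreover
\begin{equation}\label{inf}
s\ge c\,\delta\sin\pi y\qquad\text{for }L^{-1/2}\le t\le1 .
\end{equation}
Indeed, a multiple of $e^{-Ct}\sin\pi y-C/L$ is a sub-solution, which gives \eqref{inf} at distance at least $C'/L$ from the ends. On the two remaining intervals $\partial_ys$ varies by $\lesssim\delta L^{-3/4}$, so the bound extends to them.

Define the effective length $\bar n=\mu(0)^{-1}\sum_{i,j}G^\pa_{ij}(\xi^*)$. By \eqref{G} and locality, $\bar n=n+1+o(1)$. We set
\begin{equation}\label{xi}
y_i=\frac12+\frac{i-n/2}{\bar n},\qquad\xi_i(\tau)=\xi_i^*+\bar n\,\Xi(\tau/\bar n^2,y_i).
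\end{equation}
Then $\xi_i(0)=\xi_i^*$ for $i\le2n/L$. The end $\xi_0$ increases and the end $\xi_n$ decreases. By symmetry $\Xi(t,\frac12)$ is constant, so
\begin{equation}\label{shift}
\Big|\xi_i(\tau)-\xi_i^*-\bar n\delta\int_0^{1/2}\vartheta\Big|\lesssim n\,e^{-c_1\tau/\bar n^2}.
\end{equation}
We write $\bar G=G(\xi e)$, $s_j=s(\tau/\bar n^2,y_{j-1/2})$ and $v(\tau)=\delta\bar n^{-1}e^{-c_1\tau/\bar n^2}$. By \eqref{sup},
\begin{equation}\label{int}
|\dot\xi_i|\lesssim v,\qquad\int_0^\infty v^2\,d\tau\lesssim\delta^2,\qquad\int_0^\infty\|\dot{\bar G}\|\,d\tau\lesssim\delta .
\end{equation}

\begin{lemma}\label{res}
We have $|T_j(\xi)-\sigma(s_j)|\lesssim v$ and, for every $\psi$,
$$|\langle\bar G\dot\xi e+\nabla\EE(\xi e),\psi\rangle|\lesssim v\,\|\nabla\psi^\pa\| .$$
\end{lemma}
\begin{proof}
Here $O_L$ allows constants depending on $h$ and $L$. Expand the local quantities $T_j$ and $G_{ij}$ about a uniform chain. In the bulk, the terms of first order in $1/\bar n$ cancel by reflection symmetry. Near the end we use $T(\xi^*)=0$ and $s_j\lesssim jv$. For $i,j\le n/2+1$ this gives
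\begin{align*}
T_j&=\sigma(s_j)+O(h^Cve^{-cj})+O_L(v/n),\\
(\bar G^\pa\dot\xi)_i&=\frac1{\bar n}\partial_y\sigma(s)(y_i)+\Big[\sum_lG^\pa_{il}(\xi^*)-\mu(0)\Big]\dot\xi_0+O_L\Big(\frac v{n^2}+\frac vne^{-ci}\Big).
\end{align*}
Sum the second line over $i<j$. By the midpoint rule, the first term gives
$$\sigma(s_j)-\tfrac12(\bar n-n-1)\mu(0)\dot\xi_0+O_L(v/n).$$
By the choice of $\bar n$, the second gives $\frac12(\bar n-n-1)\mu(0)\dot\xi_0+O(h^Cve^{-cj})$. Hence
$$\varrho_j:=\sum_{i<j}(\bar G^\pa\dot\xi)_i-T_j=O(h^Cve^{-cj})+O_L(v/n).$$
By symmetry $\sum_i(\bar G^\pa\dot\xi)_i=0$, and the same bound holds from the other end. So $\|\varrho\|\lesssim v$, and the expression in the lemma equals $-\sum_j\varrho_j\nabla\psi^\pa_j$.
\end{proof}

\subsection{Stability of the motion}

The last assertion below keeps errors from accumulating from one scale to the next.

\begin{proposition}\label{stab}
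Let $\dot x=V(x)+\beta$ on $[0,\tau_1]$ with $\tau_1\le n^3$, and put $z=x-\xi e$. Assume that $\|z(0)\|\le\eta$ and that $z_i(0)=0$ for $i>2n/L$. Assume also that $\|\beta\|\le\beta_0(\tau)$ whenever $\|z\|\le3\eta$, where $\int\beta_0\lesssim\ep^2$. Then $\|z\|\le2\eta$ on $[0,\tau_1]$, and $\|z(\tau)\|\le\eta/10$ for $\tau\ge\bar n^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the dissipation norm.} Put
$$[\psi]_\tau^2=\|\nabla\psi^\pa\|^2+\sum_js_j|\nabla\psi_j^\perp|^2+\ep^2\|(\psi^\perp)''\|^2+n^{-4}\|\psi\|^2 .$$
Cut the chain into intervals of length comparable to $M\in[1,n]$. The Poincar\'e inequality on each of them gives
$$\|\nabla\psi\|+M^{-1/2}\|\psi\|_\infty+M^{1/2}\|\nabla\psi\|_\infty\lesssim M^{-1}\|\psi\|+M\|\psi''\| .$$
The case $M=n$ shows that $v\|\nabla\psi\|\le\ep^8[\psi]$. In particular, using the lengths $\ell_j$ of another time in $\psi''$ changes $[\psi]$ by a bounded factor. Optimizing in $M$ and using Young's inequality, we get
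\begin{equation}\label{interp}
\|\nabla z\|\|\nabla\psi\|+\|\nabla z\|_\infty\|\psi\|_\infty\lesssim\mathcal B(\psi):=\ep^{-1}\big(\|z\|[\psi]+[z]\|\psi\|\big).
\end{equation}
Let $\mathcal Q$ be the form \eqref{hess} at $\xi(\tau)$, with $T_j$ replaced by $\sigma(s_j)$ and with $n^{-4}\|\psi\|^2$ added. By Proposition \ref{chain} ii), $[\psi]^2\lesssim\mathcal Q(\psi,\psi)\lesssim[\psi]^2$.

\emph{Step 2: the equation for $z$.} Assume $\|z\|\le3\eta$ and put $\alpha=v+[z]$. By \eqref{grad},
$$\bar G\dot z=-\big[\bar G\dot\xi e+\nabla\EE(\xi e)\big]-\big[\nabla\EE(x)-\nabla\EE(\xi e)\big]-(G(x)-\bar G)V+\bar G\beta .$$
We claim that
\begin{equation}\label{weak}
|\langle\bar G\dot z,\psi\rangle+\mathcal Q(z,\psi)|\lesssim v[\psi]+\alpha\,\mathcal B(\psi)+(\beta_0+n^{-4})\|\psi\| .
\end{equation}
Lemma \ref{res} bounds the first bracket, and the cost of replacing $T_j$ by $\sigma(s_j)$.

By \eqref{interp}, $\|\nabla z\|^2\lesssim\ep^{-1}\|z\|[z]\le[z]$. Since $\EE$ is even in the transverse variables, each cubic term of its Taylor expansion has an axial factor. The non-linear part of the second bracket thus contributes
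$$\lesssim\|\nabla z^\pa\|\|\nabla z\|\|\nabla\psi\|+\|\nabla z\|^2\|\nabla\psi^\pa\|+\|\nabla z\|^3\|\nabla\psi\|\lesssim\alpha\,\mathcal B(\psi).$$
The same expansion gives $\|V(x)\|_\infty\lesssim\alpha$.

In $\langle(G(x)-\bar G)V,\psi\rangle$, the terms linear in $z^\pa$ and those of higher order in $z$ are $\lesssim\alpha[z]\|\psi\|$. It remains to treat the terms linear in $z^\perp$. In the entry $G_{ij}$, replace $z^\perp$ by an affine function with the slope $\mathsf p_j$ that $z^\perp$ has next to the atom $j$. Also replace $\psi_i$ by $\psi_j$. By locality, the total cost is
$$\lesssim\alpha\big(\|(z^\perp)''\|\|\psi\|+\|\nabla z\|\|\nabla\psi\|\big)\lesssim\alpha\,\mathcal B(\psi).$$
An affine transverse displacement is an infinitesimal rotation. What is left is therefore
$$\sum_j\Big(\sum_i\bar G^\pa_{ij}-\bar G^\perp_{ij}\Big)\ \psi_j\cdot(\mathsf p_j\otimes e+e\otimes\mathsf p_j)V_j .$$
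Since $\mu(0)=\mu^\perp(0)$, the inner sum is $\lesssim s_j+v+e^{-cd(j)}$. So this expression is $\lesssim\alpha([z]\|\psi\|+\|\nabla z\|_\infty\|\psi\|_\infty)$, and \eqref{weak} follows.

\emph{Step 3: the energy estimate.} Take $\psi=z$ in \eqref{weak}. Since $\ep^{-1}\eta=\ep^{1/2}$, the term $\alpha\mathcal B(z)$ is absorbed by $\mathcal Q(z,z)$ and $v^2$. With \eqref{G} and \eqref{int} we obtain, for $\tau'\le\tau''$,
\begin{equation}\label{energy}
\|z(\tau'')\|^2+h^{-C}\int_{\tau'}^{\tau''}[z]^2\le(1+o(1))\|z(\tau')\|^2+o(\eta^2).
\end{equation}
By continuity $\|z\|\le2\eta$ throughout, and $\int\alpha^2\lesssim\eta^2$.

\emph{Step 4: decay.} Let $\tau_1\ge\bar n^2$. By \eqref{energy} there is $\tau_0\in[L^{-1/2}\bar n^2,\bar n^2]$ such that $\psi:=z(\tau_0)$ satisfies
$$\tau_0\,[\psi]_{\tau_0}^2\lesssim\eta^2/\log L .$$
By \eqref{sup} and \eqref{inf}, $[\psi]_\tau\lesssim[\psi]_{\tau_0}$ for $\tau\le\tau_0$. Integrate \eqref{weak} over $[0,\tau_0]$ with this fixed $\psi$. Since $\int_0^{\tau_0}\alpha\lesssim\eta\sqrt{\tau_0}$, we find
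$$\|\psi\|^2\lesssim|\langle z(0),\psi\rangle|+\frac{\eta^2}{\sqrt{\log L}}+\ep^{1/2}\eta^2 .$$
For $i,i'\le n/2$ with $i\le i'$ we have $|\psi_i-\psi_{i'}|^2\le C\log\frac n{i+1}\sum_{j\le n/2}j|\nabla\psi_j|^2$. By \eqref{inf}, the last sum is $\lesssim n\delta^{-1}[\psi]_{\tau_0}^2$. Averaging over $n/4\le i'\le n/2$ gives
$$\sum_{i\le2n/L}|\psi_i|^2\lesssim\frac{\eta^2}L+\frac{n^2\log L}{\delta L}[\psi]_{\tau_0}^2\lesssim\frac{\eta^2\log L}{\delta\sqrt L}.$$
This bounds $\langle z(0),\psi\rangle$. For $h$ large and then $L$ large, we get $\|z(\tau_0)\|\le\eta/20$. We conclude by \eqref{energy} with $\tau'=\tau_0$.
\end{proof}

\section{The case of infinitely many rays. Proof of the theorem.}\label{s6}

Fix $h$ and $L$ as in Proposition \ref{stab}, with $L$ a multiple of $10$ and $L\ge5\ep^{-11}$. In this section, constants in separation estimates may depend on $h$ and $L$. The last parameter is a large integer $n_0$, and $n_j=L^jn_0$.

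For each $n\ge n_0$ we choose $\delta$ so that the shift in \eqref{shift} equals $D(n)\ell_*$ with $D(n)$ an integer. Then $\ep^{11}n\le D(n)\le\ep n$. A \emph{rod} with $n$ bonds, \emph{born} at time $\tau'$ at the site $r\in\mathbb N$ of the ray $e$, is the reference motion
$$\bar X_i(\tau)=\big(r\ell_*+\xi_i(\tau-\tau')\big)e,\qquad0\le i\le n,$$
with the bonds at the midpoints. After a time $n^2\log^2n$ it is \emph{parked}: by \eqref{shift} and Proposition \ref{chain} i), it occupies the sites $r+D(n),\dots,r+D(n)+n$, up to an error $o(\eta)$ in $\ell^2$.

\subsection{The arrangement of the rods}

Put $J=0.8L^2$, $\Lambda=2J^2=1.28L^4$ and $\Pi_k=n_0^{5/2}\Lambda^k$. For $n_0$ large and all $k\ge0$,
\begin{equation}\label{times}
2n_{2k+2}^2\log^2n_{2k+2}\le\Pi_k,\qquad2\Pi_{k+1}\le n_{2k}^3 .
\end{equation}
Write each integer $m\ge0$ as
$$m=\sum_k(\mathsf d_k+\iota_kJ^2)\Lambda^k,\qquad0\le\mathsf d_k<J^2,\quad\iota_k\in\{0,1\}.$$
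Identify $\mathsf d_k$ with a point of $\{0,\dots,J-1\}^2$, and let $e(m)$ be the direction of the vector
$$\Big(1,\ \sum_k\mathsf d_k\,(0.9L^2)^{-k-1}\Big)\in\R^3 .$$
If the digits $\mathsf d$ of two integers first differ at rank $k$, their rays make an angle at least $c(0.9L^2)^{-k}$. This is the step that needs two angular directions.

A \emph{class of level} $k$ is a set of integers sharing all the digits $\mathsf d_j$ and the digits $\iota_j$ with $j\ge k$. It has a ray $e(m)$ and a time
$$\tau_k=\lfloor m/\Lambda^k\rfloor\Pi_k+2(\Pi_1+\dots+\Pi_k)\in[m\Pi_0,\ m\Pi_0+3\Pi_k].$$
It is \emph{early} if $\iota_k=0$ and \emph{late} if $\iota_k=1$. A class of level $k+1$ is the union of an early and a late class of level $k$, and $\Pi_{k+1}\le\tau_{k+1}-\tau_k\le2\Pi_{k+1}$.

Put $r_{-1}=n_0$ and $r_k=r_{k-1}+D(n_{2k})$. To a class of level $k$ we attach the following rods \emph{of level} $k$, on its ray.
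\begin{itemize}
\item At time $\tau_k$, a rod with $n_{2k}$ bonds is born at the site $r_{k-1}$. If $k\ge1$, it absorbs the rods of the two subclasses.
\item If the class is early, this rod is absorbed at time $\tau_k+\Pi_k$ by a rod with $n_{2k+1}$ bonds born at the site $r_k$.
\end{itemize}
By \eqref{times}, every rod is parked well before it is absorbed. It then occupies some of the first $2n/L+1$ sites of the new rod, where $n$ is the number of bonds of the latter. Its particles become the corresponding particles of the new rod. All other particles of the new rod are \emph{created} at that time, and before that time we keep their $\bar X_p$ fixed.

\begin{lemma}\label{sep}
Two rods of levels $k\le k'$ that are present at the same time are at distance at least $c\,n_0(10/9)^{k'}$.
\end{lemma}
\begin{proof}
Suppose first that they lie on the same ray. They then descend from the early and the late subclass of a class of some level $j+1>k'$. The rods of the late subclass and of its descendants stay below the site $3n_{2j}$. The first of them is born at least $(J^2-3)\Pi_j$ after the time of the early subclass. By then the early rod has been extended and is parked beyond the site $D(n_{2j+1})\ge5n_{2j}$.

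Now suppose that the rays differ. A rod of level $k$ stays between the sites $r_{k-1}-1$ and $2n_{2k+1}$. If $k'\ge k+2$, then $r_{k'-1}\ge5n_{2k'-3}\ge5n_{2k+1}$, and we are done.

Finally let $k'\le k+1$, and take $m,m'$ in the two classes. Since both rods are present, $|m-m'|\le3\Lambda^{k'+1}$. So the integer parts of $m/\Lambda^{k'+2}$ and $m'/\Lambda^{k'+2}$ differ by at most $1$. If the digits $\mathsf d$ agreed up to rank $k'+2$, these integer parts would be congruent modulo $J^2$, hence equal, and the rays would coincide. The angle is therefore at least $c(0.9L^2)^{-k'}$, while both rods are at distance at least $c\,n_0L^{2k'}$ from the origin.
\end{proof}

\subsection{The problem on a bounded time interval}

Fix $\bar\tau$ and keep only the rods born at times $\tau\le\bar\tau$. Their particles form an array, as follows.
\begin{itemize}
\item A particle created at time $\tau_p$ has extinction time $t_p=-\ep^{-2}\tau_p$.
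\item If a rod with $n$ bonds is born in $(\tau,\tau+n]$, all its particles form a group at time $\tau$. Every other rod present is a group, and the remaining particles are singletons.
\item Between different groups, $d_{pp'}=(|\bar X_p-\bar X_{p'}|-h)_+$.
\end{itemize}
For $\tau\ge\bar\tau$ the groups and clearances are frozen.

Let us check \eqref{foreign}. Let $p$ be active, in a rod of level $k$ or about to be created in one, and let $p'$ lie in another group. Consider the first time $\tau'\ge\tau$ at which both exist. If they then lie in different rods, Lemma \ref{sep} applies, and they have moved by at most $1+\tau'-\tau$ in the meantime. If they lie in the same rod, then $\tau'-\tau\ge n_{2k}$ by the definition of groups. In both cases
$$d_{pp'}+(t-t_{p'})_+\ge c\,n_0(10/9)^k .$$
As in Step 4 of the proof of Proposition \ref{red}, the left side is at most $\mathsf R$ for at most $C\mathsf R^3$ particles $p'$. For $n_0$ large, the sum in \eqref{foreign} is thus at most $n_{2k+4}^{-20}$.

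Let $x$ solve $dx/dt=F(t,x)$, with every atom at its creation position at $t=0$. An atom does not move before it is created, since $F_i=0$ for $t>t_i$.

\begin{lemma}\label{track}
For every rod, $z=x-\bar X$ satisfies $\|z\|\le2\eta$ from its birth to its absorption, or to the time $\bar\tau$.
\end{lemma}
\begin{proof}
Let the rod $\CC$ have $n$ bonds, be born at $\tau'$, and be absorbed at $\tau''$ by a rod $\CC''$ with $n''$ bonds. On $\CC$ put $\beta=-\ep^{-2}F-V$, where $V$ is the field of the immortal chain. We estimate $\beta$ when $\|z\|\le3\eta$.

Apply Proposition \ref{red} ii) with $M=n$. Up to an error $n^{-10}$, we may replace $F$ by the field of the isolated chain $\CC$ for $\tau\le\tau''-n''/2$, and by that of $\CC''$ afterwards. In both chains the inherited particles may be taken immortal.

In the second period, Proposition \ref{red} i) gives $|\beta_i|\lesssim e^{-d(i)}$. With $\mathsf t=\ep^{-2}(\tau''-\tau)$, part ii) and the bound on $F$ give $|\beta_i|\lesssim e^{-\nu\mathsf t/4}+n^{-10}$. Taking the geometric mean, $\|\beta\|\lesssim e^{-\nu\mathsf t/8}+n^{-5}$.

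In the first period put $\mathsf t=\ep^{-2}(\tau-\tau')$. Part ii) gives $|\beta_i|\lesssim e^{-\nu\mathsf t/2}$ for all $x$. By interpolation and i), the Lipschitz constant of $\beta$ in $\ell^2$ is $\lesssim e^{-\nu\mathsf t/8}$. So it suffices to take $x=\bar X$.

Let $M_i$ be the index distance from $i$ to the ends of $\CC$ and of its inherited pieces; there are at most six such points. Within that distance all extinction times agree. If the lengths $\ell_j$ agreed as well, the atom $i$ would be at rest in both truncated chains, by symmetry. In fact, by \eqref{sup} and Proposition \ref{chain} i), consecutive lengths differ by $\lesssim1/n+e^{-cd(j)}$. Part i) therefore gives $|\beta_i|\lesssim e^{-cM_i}+1/n$. Combining the two bounds with exponents $\frac34$ and $\frac14$, we get $\|\beta\|\lesssim e^{-\nu\mathsf t/8}$.

Since $\tau''-\tau'\le n^3$, the hypothesis on $\beta$ in Proposition \ref{stab} holds. We conclude by induction on the births. A rod of level $0$ that absorbs nothing starts with $z=0$. Any other rod inherits at most two pieces, each with error at most $\eta/10$. Their parked positions agree with the new reference positions up to $o(\eta)$, and the created atoms have $z_i=0$. So Proposition \ref{stab} applies again.
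\end{proof}

By Lemma \ref{track}, for $\tau\le\bar\tau$ the atoms of each group with more than one particle form a configuration in $\mathcal O$. All particles stay within $O(1)$ of their reference positions. Hence all cut-offs equal $1$. By Proposition \ref{red} iii), formula \eqref{u} defines a solution of \eqref{main} for $-\ep^{-2}\bar\tau\le t\le0$, bounded independently of $\bar\tau$.

Put $T_0=\ep^{-2}\Pi_0$. For $1\le m\le\bar\tau/\Pi_0$, a rod of level $0$ is born on the ray $e(m)$ at $t=-mT_0$. Let $y^m$ be the position of its first atom, so that $|y^m|\le R:=n_0\ell_*+1$. By Lemma \ref{spike} i) and Proposition \ref{red} iii),
\begin{equation}\label{pulse}
u(-mT_0,y^m)\ge\tfrac34W(0),\qquad u(-mT_0+t_*+1,y^m)\le\theta\le\tfrac14W(0).
\end{equation}

\subsection{Passage to an entire solution}

\begin{proof}[Proof of Theorem \ref{thm}]
Take $\bar\tau=2j\Pi_0$ and translate time by $jT_0$, so that the solution is defined for $|t|\le jT_0$. By parabolic estimates, a subsequence converges locally uniformly as $j\to\infty$ to a bounded entire solution $u$. The inequalities \eqref{pulse} pass to the limit. They give \eqref{osc} with $T=T_0+t_*+1$ and $c=W(0)/2$.

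Suppose that $u(t_n,\cdot)$ converged to a steady state. A subsequence of $u(t_n+\cdot,\cdot)$ would converge to a bounded solution with this initial value, which is stationary for $t\ge0$ by uniqueness. This contradicts \eqref{osc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every element of the closure of the orbit of $u$ satisfies \eqref{osc}. This compact invariant set contains a minimal set, and the latter carries an invariant probability measure.

In the construction we may omit any of the rods with $n_0$ bonds. Their particles are then created at the next birth, and no estimate changes. For an omitted $m$, Lemma \ref{sep} and Proposition \ref{red} iii) give $u(-mT_0,y^m)\le\frac14W(0)$. Make all possible choices for $m=j,\dots,j+l-1$, and let $j\to\infty$ along a common subsequence. We obtain $2^l$ entire solutions, any two of which differ by at least $W(0)/2$ somewhere in $[-lT_0,0]\times\overline{B_R}$. The entropy is therefore at least $(\log2)/T_0$.
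\end{proof}

\end{document}
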